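# From invariants of tori to the sphere spectrum

Claude

*Autonomous unpublished manuscript*

## Abstract

Factorization homology assigns to a commutative ring spectrum $B$ and a manifold $M$ a spectrum $\mathbf T(B;M)$, on which the symmetries of $M$ act. For the circle it is topological Hochschild homology. We determine what the fixed points converge to when the circle is replaced by tori of growing dimension. For $B=\mathbb F_p$ the answer is the $p$-complete sphere spectrum:
$$\lim_{X\text{ a torus}}\mathbf T(\mathbb F_p;X)\simeq \mathbb S^\wedge_p,\qquad\quad \lim_n \mathbf T(\mathbb F_p;T^n)^{hT^n}\simeq(\mathbb S^\wedge_p)^{BT^\infty}.$$
Every positive $p$-primary stable stem is a direct summand of the homotopy of $\mathbf T(\mathbb F_p;T^n)^{hT^n}$ for large $n$, and we bound the $n$ needed to detect a given element.

For an arbitrary map of connective commutative ring spectra, the limit is infinitesimal cohomology. This gives analogues over any base of two characteristic zero theorems, due to Feigin–Tsygan and to Goodwillie. We also characterize the group actions on manifolds which can take the place of the rotations of the circle.

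## Introduction

Andrade [And] defined invariants $\mathbf T(A;M)$ of $E_n$-algebras, starting from the wish to build the rotations of the circle into the definition of $THH$. This text asks how much these invariants know once the symmetries of $M$ are taken into account.

The simplest coefficients already show that the symmetries matter. Each $\mathbf T(\mathbb F_p;M)$, for $M$ nonempty, is an $\mathbb F_p$-module. Yet the homotopy fixed points of the circle on $\mathbf T(\mathbb F_p;S^1)$ have $\pi_0=\mathbb Z_p$, and each further circle raises the chromatic height by one. The projections between tori arrange these rings in a tower
$$\cdots\longrightarrow \mathbf T(\mathbb F_p;T^2)^{hT^2}\longrightarrow \mathbf T(\mathbb F_p;T^1)^{hT^1}\longrightarrow\mathbb F_p .$$

We prove that its limit is the ring of $\mathbb S^\wedge_p$-valued cochains on $BT^\infty$. If one takes the limit over the ∞-category $\mathcal T$ of all unpointed tori, the classifying space disappears:
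$$\lim_{X\in\mathcal T}\mathbf T(\mathbb F_p;X)\simeq\mathbb S^\wedge_p,\qquad\quad \lim_{X\in\mathcal T}\mathbf T(\mathbb Z;X)\simeq\mathbb S .$$
Informally, a torus of infinite dimension, taken with its translations, behaves like the empty manifold.

The general statement is theorem 8.1. For every map $k\to B$ of connective commutative rings, the limit of the relative invariants $\mathbf T_k(B;X)$ is the infinitesimal cohomology of $B$ over $k$. Theorem 8.3 says that, $p$-adically, the circle can be replaced by a compact connected manifold $M$ with an action of a group $G$ exactly when the action has no homological fixed point modulo $p$.

Theorem 11.1 concerns the finite stages. An element of the $t$-stem of Adams filtration $s$ is nonzero in $\mathbf T(\mathbb F_p;T^n)^{hT^n}$ as soon as
$$n\ge (s+1)m,\qquad\text{where } p^m>s+t .$$
The same holds for every connective commutative ring in which $p$ is not invertible.

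The bound on $n$ grows with $t$, so we do not show that a whole periodic family is detected by one torus. We also treat only commutative coefficients, since tori of all dimensions are used at once.

### Bibliographic references and influences

The study of torus actions on iterated $THH$ was begun by Brun, Carlsson, Douglas and Dundas [BCD, CDD], with the aim of reaching higher chromatic phenomena; see also Rognes [Ro]. Veen [Ve] showed that $v_{n-1}$ is nonzero in the connective Morava $K$-theory of $\mathbf T(\mathbb F_p;T^n)^{hT^n}$ for $p\geq5$ and $n\le p$. Zha [Zha] has recently proved that this ring has height exactly $n-1$ for all $n$ and $p$, along with a corresponding result for connective rings. In particular, no finite stage of the tower has $\mathbb S^\wedge_p$ as a retract. Particular $\beta$-elements were detected by trace methods in [AK]. We use none of these results, and we know of no earlier determination of the limit.

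Over $\mathbb Q$ one circle suffices. Periodic cyclic homology computes infinitesimal cohomology [FT] and is insensitive to nilpotent ideals [Go]. Both statements fail in characteristic $p$.

The tools have the following origins.

- Filtrations of $\mathbf T(B;X)$ by extended powers appear in [Ku] and [AF]. The adic filtration is treated in [BM], and the definition of infinitesimal cohomology by its universal property follows Antieau [Ant].
- The relation between Amitsur complexes and completions is due to Carlsson [Ca]; see also [Bh].
- The telescope argument of section 7 is that of Hopkins–Smith [HS], in the equivariant form used in [BGH].
- The Euler classes of section 10 come from the localization theorem in equivariant cohomology [Qu].

## Summary

Chapter I fixes terminology. Chapter II filters $\mathbf T_k(B;X)$ and compares it with its completed value on the empty manifold. The difference is built from very simple functors of $X$, which chapter III shows to vanish in the limit. Chapter IV deduces the convergence theorems. Chapter V treats a single torus.

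# Chapter I. Basic terminology

### Introduction

This chapter collects conventions and a few standard facts.

### Summary

Section 1 concerns spectra, section 2 the invariants, and section 3 Amitsur complexes.

## 1. Spectra

**1.1. Convention.** We work with ∞-categories. A *ring* is an $E_\infty$-ring spectrum, and $k\to B$ always denotes a map of connective rings. A spectrum is *$m$-connective* if its homotopy vanishes below degree $m$. The suspension spectrum of a space $X$ is written $X_+$. We fix a prime $p$. A *$p$-adic equivalence* is a map which becomes an equivalence modulo $p$.

A spectrum with $G$-action is a functor $E$ from $BG$ to spectra. Given $K\to BG$, we write $\Gamma(K;E)$ for the limit of $E$ over $K$, or $E^K$ if the action is trivial. For a finite complex $K$ this is a finite limit, so it commutes with every exact functor.

**1.2. Lemma – null maps and extensions.** *Let $f:Z\to Z'$ be a map in a stable symmetric monoidal ∞-category. Suppose $E$ has a finite filtration with quotients $E_1,\dots,E_r$, and each $f\otimes E_l$ is null. Then $f^{\otimes r}\otimes E$ is null.*

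*Proof.* Write $E'\to E\to E_r$ for the last step of the filtration. As $f\otimes E_r$ is null, $f\otimes E$ lifts to $Z'\otimes E'$. By induction $f^{\otimes r-1}\otimes E'$ is null. ∎

## 2. The invariants

**2.1. Definition.** For a space $X$, let $\mathbf T_k(B;X)$ be the colimit, in commutative $k$-algebras, of the constant diagram on $X$ with value $B$. We omit $k$ when $k=\mathbb S$.

For a manifold this is factorization homology [HA, 5.5.3.8]. Note that $\mathbf T_k(B;\emptyset)=k$, and that $X\to *$ induces a map $\mathbf T_k(B;X)\to B$.

**2.2. Definition – admissible spaces.** A nonempty space $X$ is *admissible* for $k\to B$ if $X$ is connected or $\pi_0k\to\pi_0B$ is onto.

**2.3. Observation.** If $X$ is admissible, the fibre of $\mathbf T_k(B;X)\to B$ is $1$-connective. Indeed, a point of $X$ provides a section. Moreover, $\pi_0\mathbf T_k(B;X)$ is the tensor product over $\pi_0k$ of copies of $\pi_0B$ indexed by $\pi_0X$, and this is $\pi_0B$.

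**2.4. Construction – the two limits.** Let $F$ be a functor from spaces to spectra.

Let $\mathcal T$ be the full subcategory of unpointed spaces on the tori $T^n$, $n\ge0$. It has a terminal object, so it is weakly contractible. We consider $\lim_{\mathcal T}F$.

Let a topological group $G$ act on $M$. The projection $M^{n+1}\to M^n$ is equivariant for $G^n\subset G^{n+1}$. This gives a tower with maps
$$F(M^{n+1})^{hG^{n+1}}\longrightarrow F(M^{n+1})^{hG^n}\longrightarrow F(M^n)^{hG^n}.$$
If $F$ is constant with value $E$, its limit is $E^{BG^\infty}$, where $BG^\infty=\operatorname{colim}_nBG^n$. Tori always act on themselves by translation.

## 3. Amitsur complexes

For a $k$-module $E$, put
$$C_B(E)=\operatorname{Tot}\big(E\otimes_kB^{\otimes_k\bullet+1}\big).$$
We use three standard facts; see [HA, §1.2.4] and [MNN, §2].

- For a cosimplicial spectrum $Y$, $\operatorname{Tot}_sY$ is the limit of $Y$ over the nonempty subsets of $[s]=\{0,\dots,s\}$.
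- The fibre of $\operatorname{Tot}_sY\to\operatorname{Tot}_{s-1}Y$ is a retract of $\Sigma^{-s}Y^s$.
- The fibre of $E\to\operatorname{Tot}_s(E\otimes_kB^{\otimes_k\bullet+1})$ is $E\otimes_kJ^{\otimes_ks+1}$, where $J$ is the fibre of $k\to B$.

**3.1. Lemma.** *Suppose $\pi_0k\to\pi_0B$ is onto, with kernel $I$.*

*(a) If $E$ is bounded below and each $\pi_iE$ is killed by a power of $I$, then $E\simeq C_B(E)$.*

*(b) If $I$ is finitely generated, then $C_B(k)$ is the derived completion $k^\wedge_I$.*

*Proof.* (a) The fibre $\Phi(E)=\lim_sE\otimes_kJ^{\otimes_ks}$ of $E\to C_B(E)$ is exact in $E$. It vanishes on $B$-modules, for which the Amitsur complex is split. Hence it vanishes on every truncation $\tau_{<m}E$, and $\Phi(E)\simeq\Phi(\tau_{\ge m}E)$. As $J$ is connective, the latter is $(m-1)$-connective. Since $m$ is arbitrary, $\Phi(E)=0$.

(b) The module $C_B(k)$ is $I$-complete, being a limit of $k$-modules whose homotopy is killed by $I$. Let $P$ be the Koszul complex on a finite set of generators of $I$. It is perfect and satisfies the hypothesis of (a). So $P\otimes_kC_B(k)\simeq C_B(P)\simeq P$. These two properties characterize the completion. ∎

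# Chapter II. The empty manifold

### Introduction

The invariant $\mathbf T_k(B;X)$ has a natural filtration, which is complete when $X$ is admissible. For the empty manifold it need not be complete. Its completion there is the ring we are looking for.

### Summary

Section 4 recalls the adic filtration, with proofs. Section 5 applies it to the invariants.

## 4. The adic filtration

A *filtered spectrum* is a diagram $R^0\leftarrow R^1\leftarrow\cdots$. We put $\operatorname{gr}^jR=R^j/R^{j+1}$. For the Day convolution, the functors $R\mapsto R^0$, $R\mapsto\operatorname{gr}R$ and $R\mapsto \operatorname{gr}^0R$ are symmetric monoidal, and they preserve limits and colimits. If $R$ is a filtered ring, its completion $\lim_NR^0/R^{N+1}$ is a ring.

**4.1. Definition.** Let $\operatorname{ad}$ be the left adjoint of the functor $R\mapsto(R^0\to\operatorname{gr}^0R)$ from filtered rings to arrows of rings.

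**4.2. Proposition.** *Let $R=\operatorname{ad}(A\to A')$.*

*(a) The unit identifies $A\to A'$ with $R^0\to\operatorname{gr}^0R$.*

*(b) The graded ring $\operatorname{gr}R$ is the free commutative $A'$-algebra on $\operatorname{gr}^1R$.*

*(c) If $A$ is connective and $A\to A'$ has $1$-connective fibre, then $R^j$ is $j$-connective.*

*Proof.* Let $u:P\to P'$ be a map of spectra with fibre $P''$. The left adjoint of $R\mapsto(R^0\to\operatorname{gr}^0R)$ on filtered spectra sends $u$ to $(P\leftarrow P''\leftarrow0\leftarrow\cdots)$. Hence
$$\operatorname{ad}(\operatorname{Sym}u)=\operatorname{Sym}(P\leftarrow P''\leftarrow0\leftarrow\cdots).$$
This has $R^0=\operatorname{Sym}P$ and $\operatorname{gr}^jR=\operatorname{Sym}P'\otimes\operatorname{Sym}^jP''$. So (a) and (b) hold for free arrows. Every arrow is the geometric realization of its bar resolution by free arrows, and all functors involved in (a) and (b) preserve geometric realizations. This proves (a) and (b).

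For (c), suppose $P$ is connective and $P''$ is $1$-connective. The $j$-th stage of $\operatorname{Sym}^i(P\leftarrow P''\leftarrow0\leftarrow\cdots)$ is a finite extension of the spectra $\operatorname{Sym}^{i-l}P'\otimes\operatorname{Sym}^lP''$ with $j\le l\le i$. It is therefore $j$-connective. This proves (c) for $\operatorname{Sym}u$. Taking $j=1$ shows that $\operatorname{Sym}u$ again has connective source and $1$-connective fibre. So (c) holds for each term of the bar resolution of $A\to A'$, and hence for its realization. ∎

## 5. Filtration of the invariants

**5.1. Construction.** Let $R(X)=\operatorname{ad}(\mathbf T_k(B;X)\to B)$, and put
$$F_N(X)=R^0(X)/R^{N+1}(X),\qquad \overline F_N(X)=\operatorname{cofib}\big(F_N(\emptyset)\to F_N(X)\big).$$
The *infinitesimal cohomology* of $B$ over $k$ is the ring
$$\operatorname{Inf}(B/k)=\lim_NF_N(\emptyset).$$

If $X$ is admissible, then $\mathbf T_k(B;X)\to F_N(X)$ has $(N+1)$-connective fibre, by 2.3 and 4.2(c). Thus
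$$\mathbf T_k(B;X)\simeq\lim_NF_N(X).\tag{5a}$$
So $\emptyset\to X$ induces a ring map $\operatorname{Inf}(B/k)\to\mathbf T_k(B;X)$, natural in admissible $X$.

**5.2. Definition – elementary functors.** An *elementary functor of degree* $i\ge1$ is a functor on spaces of the form
$$D_E(X)=(X^i_+\otimes E)_{h\Sigma_i},$$
where $E$ is a bounded below spectrum with $\Sigma_i$-action.

**5.3. Proposition.** *The functor $\overline F_N$ has a finite filtration whose quotients are elementary functors of degrees between $1$ and $N$.*

*Proof.* Let $L=\operatorname{gr}^1R(\emptyset)$. Among arrows under $k\to B$, the arrow $\mathbf T_k(B;X)\to B$ is the colimit of the constant diagram on $X$ with value $\mathrm{id}_B$.

We have $\operatorname{ad}(\mathrm{id}_B)=(B\leftarrow0\leftarrow\cdots)$. By 4.2(b), the functor $\operatorname{gr}\circ\operatorname{ad}$ therefore sends $(k\to B)\to\mathrm{id}_B$ to $\operatorname{Sym}_B(L\to0)$. Both $\operatorname{gr}\circ\operatorname{ad}$ and $\operatorname{Sym}_B$ preserve colimits. Hence, naturally in $X$,
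$$\operatorname{gr}^jR(X)\simeq\operatorname{Sym}^j_B(L_X),\qquad L_X=\operatorname{cofib}(X_+\otimes L\to L).$$
For $X=S^1$, 4.2(c) shows that $L_X=\Sigma^2L$ is $1$-connective. So $L$ is bounded below.

The cofibre sequence $L\to L_X\to X_+\otimes\Sigma L$ gives $\operatorname{Sym}^j_B(L_X)$ a natural finite increasing filtration. Its quotients are
$$\operatorname{Sym}^{j-i}_B(L)\otimes_B\operatorname{Sym}^i_B(X_+\otimes\Sigma L),\qquad 0\le i\le j.$$
The bottom term, $i=0$, is the value at $\emptyset$. For $i\ge1$ the quotient is $D_E(X)$ with $E=\operatorname{Sym}^{j-i}_B(L)\otimes_B(\Sigma L)^{\otimes_Bi}$. Finally, $F_N$ is an extension of the functors $\operatorname{gr}^jR$ with $j\le N$. ∎

**5.4. Proposition.** *If $\pi_0k\to\pi_0B$ is onto, then $\operatorname{Inf}(B/k)\simeq C_B(k)$, naturally in $k\to B$.*

*Proof.* Let $D_E$ be elementary of degree $i$, and let $s\ge i$. Consider the cube $U\mapsto U^i_+$ on the subsets of $[s]$. Its total cofibre is a sum of spheres indexed by the surjections $\{1,\dots,i\}\to[s]$, and there are none. Hence the cube $U\mapsto D_E(U)$ is cocartesian, and so cartesian. Since $D_E(\emptyset)=0$, we get $\operatorname{Tot}_sD_E([\bullet])=0$.

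By 5.3, $F_N(\emptyset)\simeq\operatorname{Tot}F_N([\bullet])$. The sets $[q]$ are admissible, and $\mathbf T_k(B;[q])=B^{\otimes_kq+1}$. Take the limit over $N$ and apply (5a). ∎

# Chapter III. Actions without homological fixed points

### Introduction

We show that elementary functors vanish in the limits of 2.4. There is a difficulty. Although $T^n$ acts freely on itself, it does not act freely on its symmetric powers, and homotopy fixed points do not commute with the homotopy orbits of $\Sigma_i$. We get around this by restricting to a finite part of the classifying space and proving a nilpotence statement.

### Summary

Section 6 gives the condition on the action. Section 7 proves the nilpotence and the vanishing.

## 6. Witnesses

Let a topological group $G$ act on a space $M$ which has the homotopy type of a finite complex. Let $R$ be $\mathbb S$ or $\mathbb F_p$.

**6.1. Definition.** A *homological fixed point modulo $p$* is an element of $\pi_0(\mathbb F_p\otimes M_+)^{hG}$ whose image under
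$$\pi_0(\mathbb F_p\otimes M_+)^{hG}\longrightarrow H_0(M;\mathbb F_p)\longrightarrow\mathbb F_p$$
is $1$.

Given a pointed finite complex $K$ and a pointed map $K\to BG$, evaluation at the base point and the map $M\to *$ give
$$\theta:\Gamma(K;M_+)\longrightarrow M_+\longrightarrow\mathbb S .$$
We call $K$ a *witness over $R$* if the composite of $\theta$ with $\mathbb S\to R$ is null.

**6.2. Lemma.** *If there is no homological fixed point modulo $p$, there is a witness over $\mathbb F_p$.*

*Proof.* Write $BG$ as the filtered colimit of its pointed finite subcomplexes $K$. The homotopy groups of $\Gamma(K;\mathbb F_p\otimes M_+)$ are finite. Hence
$$\pi_0(\mathbb F_p\otimes M_+)^{hG}=\lim_KH_0(\Gamma(K;M_+);\mathbb F_p).$$
A cofiltered limit of nonempty finite sets is nonempty. So for some $K$, the element $1$ is not in the image of $H_0(\theta;\mathbb F_p)$. Then $H_0(\theta;\mathbb F_p)=0$, and this says that $K$ is a witness. ∎

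**6.3. Lemma.** *The action of $T^4$ on itself has a witness over $\mathbb S$.*

*Proof.* Consider first the circle, with $K=\mathbb{CP}^1\subset BT^1$ and $Z=\Gamma(K;T^1_+)$. In the spectral sequence computing $H_*(Z;\mathbb Z)$, the differential
$$H^0(K;H_0T^1)\longrightarrow H^2(K;H_1T^1)$$
is given by the Euler class of the Hopf bundle, so it is an isomorphism. Thus $Z$ has homology $\mathbb Z$ in degrees $-2$ and $1$ only, and there is a cofibre sequence $\Sigma^{-2}\mathbb S\to Z\to\Sigma\mathbb S$.

Since $\pi_{-2}\mathbb S=0$, the map $\theta$ factors through an element of $\pi_1\mathbb S$. So $\theta^{\otimes4}$ factors through an element of $\pi_4\mathbb S=0$. Hence $(\mathbb{CP}^1)^4$ is a witness for $T^4$. ∎

## 7. Vanishing of elementary functors

**7.1. Proposition – nilpotence.** *Let $K$ be a witness over $R$, and let $i\ge1$. There is an $r$ such that, for every $R$-module $E$ with an $R$-linear action of $\Sigma_i$, the map*
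$$\Gamma\big(K^r;D_E(X\times M^r)\big)\longrightarrow D_E(X)$$
*given by evaluation and projection is null as a natural transformation in $X$.*

*Proof.* We use genuine $\Sigma_i$-spectra, through the following standard facts (see [MNN, §§5–6]). The unit is compact, and finite $\Sigma_i$-complexes are dualizable. The geometric fixed point functors $\Phi^H$ are symmetric monoidal, preserve colimits, send $Y_+$ to $Y^H_+$, and are jointly conservative. We regard $R$ as a genuine spectrum by inflation, so that $\Phi^HR=R$.

The power $M^i$ is a finite genuine $\Sigma_i$-space on which $G$ acts. Form the dualizable genuine spectrum $Z_i=\Gamma(K;M^i_+)$, with its map $\theta_i:Z_i\to\mathbb S$.

Let $H\subset\Sigma_i$ have $c$ orbits on $\{1,\dots,i\}$. Then $\Phi^HZ_i=\Gamma(K;M^c_+)$. Since $c\ge1$, projection to a factor shows that $\Phi^H\theta_i$ factors through $\theta$. Hence $\Phi^HZ_i\to\mathbb S\to R$ is null.

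Now use the dual map $\mathbb S\to Z_i^\vee$ to form the telescope
$$U=\operatorname{colim}\big(R\to Z_i^\vee\otimes R\to(Z_i^\vee)^{\otimes2}\otimes R\to\cdots\big).$$
Each $\Phi^H$ sends all the maps in this sequence to null maps. So $U=0$. By compactness of the unit, $\mathbb S\to(Z_i^\vee)^{\otimes r}\otimes R$ is null for some $r$. Equivalently, $Z_i^{\otimes r}\to\mathbb S\to R$ is null.

Pass to underlying spectra with $\Sigma_i$-action. The identity of $E$ factors as $E\to R\otimes E\to E$, so $\theta_i^{\otimes r}\otimes E$ is equivariantly null. Because $K$ is finite,
$$\Gamma\big(K^r;D_E(X\times M^r)\big)\simeq\big(X^i_+\otimes Z_i^{\otimes r}\otimes E\big)_{h\Sigma_i},$$
and the transformation in the statement is induced by $\theta_i^{\otimes r}\otimes E$. ∎

**7.2. Proposition – vanishing.** *Let $D=D_E$ be an elementary functor.*

*(a) $\lim_{\mathcal T}D=0$.*

*(b) $\lim_nD(T^n)^{hT^n}=0$.*

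*(c) If the action of $G$ on $M$ has no homological fixed point modulo $p$, then $\lim_nD(M^n)^{hG^n}$ vanishes modulo $p$.*

*Proof.* (a) Take $M=T^4$, with the witness $K$ of 6.3 and the integer $r$ of 7.1. The action of $T^{4r}$ on itself defines a functor $\mathcal T\times K^r\to\mathcal T$ with values $X\times T^{4r}$. Restriction along it gives the first map in
$$\lim_{X\in\mathcal T}D(X)\longrightarrow\lim_{X\in\mathcal T}\Gamma\big(K^r;D(X\times T^{4r})\big)\longrightarrow\lim_{X\in\mathcal T}D(X).$$
The composite is the identity, because the projections $X\times T^{4r}\to X$ form a natural transformation of endofunctors of $\mathcal T$. The second map is null by 7.1.

(b) In the situation of 7.1, consider the map $D(X\times M^r)^{hG^r}\to D(X)$. It factors through $\Gamma(K^r;D(X\times M^r))$, so it is null naturally in $X$. In particular, it is null equivariantly for any group acting on $X$. With $M=G=T^4$ and $X=T^n$, we find that every $4r$-fold composite in the tower is null.

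(c) Write $\Lambda(E)=\lim_nD_E(M^n)^{hG^n}$. If $E$ is an $\mathbb F_p$-module with $\mathbb F_p$-linear action, then $\Lambda(E)=0$, by 6.2 and the argument for (b).

In general, $\Lambda$ is exact. Homotopy orbits preserve connectivity, so $D_E(X)\simeq\lim_lD_{\tau_{\le l}E}(X)$, and therefore $\Lambda(E)\simeq\lim_l\Lambda(\tau_{\le l}E)$. The spectrum $E/p$ is bounded below and its homotopy is killed by $p^2$. So each $\tau_{\le l}(E/p)$ is a finite extension of shifts of discrete $\mathbb F_p[\Sigma_i]$-modules. Hence $\Lambda(E)/p=\Lambda(E/p)=0$. ∎

# Chapter IV. Convergence

### Introduction

The two preceding chapters combine to identify the limits. We then make the answer explicit in several cases.

### Summary

Section 8 proves the convergence theorems. Section 9 treats nilpotent extensions, ordinary algebras and perfectoid rings.

## 8. The limits

**8.1. Theorem – tori.** *For every map $k\to B$ of connective rings, the natural ring maps*
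$$\operatorname{Inf}(B/k)\longrightarrow\lim_{X\in\mathcal T}\mathbf T_k(B;X),\qquad \operatorname{Inf}(B/k)^{BT^\infty}\longrightarrow\lim_n\mathbf T_k(B;T^n)^{hT^n}$$
*are equivalences. If $\pi_0k\to\pi_0B$ is onto with finitely generated kernel $I$, then $\operatorname{Inf}(B/k)\simeq k^\wedge_I$.*

*Proof.* Tori are admissible. By (5a), the cofibres of the two maps are
$$\lim_N\lim_{\mathcal T}\overline F_N\qquad\text{and}\qquad\lim_N\lim_n\overline F_N(T^n)^{hT^n}.$$
They vanish by 5.3 and 7.2. The last assertion follows from 5.4 and 3.1(b). ∎

**8.2. Corollary – the sphere spectrum.** *The unit maps induce equivalences*
$$\mathbb S\simeq\lim_{X\in\mathcal T}\mathbf T(\mathbb Z;X),\qquad \mathbb S^{BT^\infty}\simeq\lim_n\mathbf T(\mathbb Z;T^n)^{hT^n},$$
$$\mathbb S^\wedge_p\simeq\lim_{X\in\mathcal T}\mathbf T(\mathbb F_p;X),\qquad(\mathbb S^\wedge_p)^{BT^\infty}\simeq\lim_n\mathbf T(\mathbb F_p;T^n)^{hT^n}.$$

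**8.3. Theorem – general manifolds.** *Let a topological group $G$ act on a compact connected manifold $M$. The following are equivalent.*

*(i) The action has no homological fixed point modulo $p$.*

*(ii) For every map $k\to B$ of connective rings,*
$$\operatorname{Inf}(B/k)^{BG^\infty}\longrightarrow\lim_n\mathbf T_k(B;M^n)^{hG^n}$$
*is a $p$-adic equivalence.*

*Proof.* That (i) implies (ii) follows as in 8.1, using 7.2(c).

For the converse, take $k=\mathbb F_p$ and $B=\operatorname{Sym}_k(\Sigma k)$. Then $\operatorname{Inf}(B/k)=k$ by 8.1, and $\mathbf T_k(B;X)=\operatorname{Sym}_k(\Sigma k\otimes X_+)$. The cofibre of the unit has $\Sigma k\otimes X_+$ as a natural summand. So (ii) forces
$$\lim_n(\mathbb F_p\otimes M^n_+)^{hG^n}=0 .$$
If there were a homological fixed point, its external powers would form a nonzero element of $\lim_n\pi_0(\mathbb F_p\otimes M^n_+)^{hG^n}$. By the Milnor sequence this element would lift to the limit spectrum, a contradiction. ∎

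**8.4. Examples.** Suppose $G$ contains a circle acting smoothly and freely on $M$. Then $(\mathbb F_p\otimes M_+)^{hT^1}\simeq\Sigma\,\mathbb F_p\otimes(M/T^1)_+$ has $\pi_0=0$, so (i) holds at every prime. This covers every nontrivial compact connected Lie group acting on itself, and the rotations of every odd-dimensional sphere.

If $p$ does not divide the Euler characteristic of $M$, the Becker–Gottlieb transfer provides a homological fixed point for every $G$, and (ii) fails.

## 9. Identification of the limit

**9.1. Lemma – descent in the base.** *For maps of connective rings $k\to P\to B$,*
$$\operatorname{Inf}(B/k)\simeq\operatorname{Tot}\operatorname{Inf}(B/P^{\otimes_k\bullet+1}).$$

*Proof.* For a torus $X$, let $A=\mathbf T_k(B;X)$ and $A'=\mathbf T_P(B;X)$. A map of $k$-algebras $A\to C$ is a map $X\to\operatorname{Map}_k(B,C)$. An extension to $A'$ is a factorization of the composite $X\to\operatorname{Map}_k(P,C)$ through a point. An extension to $\mathbf T_{P^{\otimes_kq+1}}(B;X)$ consists of $q+1$ such factorizations.

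So $\mathbf T_{P^{\otimes_k\bullet+1}}(B;X)$ is the Amitsur complex of $A\to A'$. This map is an isomorphism on $\pi_0$, so the totalization is $A$ by 3.1(a). Take the limit over $X\in\mathcal T$ and apply 8.1. ∎

**9.2. Corollary – nilpotent extensions.** *Let $B\to B'$ be a map of connective $k$-algebras which is onto on $\pi_0$, with nilpotent kernel. Then it induces an equivalence*
$$\lim_n\mathbf T_k(B;T^n)^{hT^n}\simeq\lim_n\mathbf T_k(B';T^n)^{hT^n},$$
*and likewise for the limits over $\mathcal T$.*

*Proof.* By 8.1 we must show that $\operatorname{Inf}(B/k)\to\operatorname{Inf}(B'/k)$ is an equivalence. By 9.1 with $P=B$, we may assume that $\pi_0k\to\pi_0B$ is onto. By 5.4, the map is then $C_B(k)\to C_{B'}(k)$.

Let $I\subset I'$ be the kernels of $\pi_0k\to\pi_0B$ and $\pi_0k\to\pi_0B'$. A power of $I'$ lies in $I$. For $A\in\{B,B'\}$, let $C_{A,B'}$ be the double totalization of $A^{\otimes_k\bullet+1}\otimes_kB'^{\otimes_k\bullet+1}$. Applying 3.1(a) in each direction shows that both maps
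$$C_A(k)\longrightarrow C_{A,B'}\longleftarrow C_{B'}(k)$$
are equivalences. They are natural in $A$, and the claim follows. ∎

**9.3. Corollary – ordinary algebras.** *Let $k$ be a discrete noetherian ring and $B$ a discrete $k$-algebra of finite type. Then*
$$\lim_{X\in\mathcal T}\mathbf T_k(B;X)\simeq R\Gamma\big((\operatorname{Spec}B/k)_{\mathrm{inf}},\mathcal O\big),$$
*the cohomology of Grothendieck's infinitesimal site.*

*Proof.* Choose a surjection $P\to B$ from a polynomial algebra on finitely many variables. By 9.1 and 8.1, the limit is the totalization of the completions of the noetherian rings $P^{\otimes_kq+1}$ along their surjections to $B$. This is the Čech–Alexander complex, which computes the cohomology of the infinitesimal site [Gr, §5]. ∎

For a perfect $\mathbb F_p$-algebra $P$, let $\mathbb S_{W(P)}$ be the ring of spherical Witt vectors [Ell, 5.2.7]. It is connective and $p$-complete, has $\pi_0=W(P)$, and satisfies $\mathbb F_p\otimes\mathbb S_{W(P)}\simeq P$. Maps from it to a connective $p$-complete ring $B$ correspond to maps $P\to\pi_0B/p$.

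**9.4. Corollary – perfectoid rings.** *If $B$ is a perfectoid ring with tilt $B^\flat$, then*
$$\lim_{X\in\mathcal T}\mathbf T(B;X)^\wedge_p\simeq\mathbb S_{W(B^\flat)}.$$

*Proof.* Put $k=\mathbb S_{W(B^\flat)}$. The map $\pi_0k\to B$ is onto with principal kernel $(\xi)$, and $B^\flat$ is $\xi$-complete [BMS, §3]. As a module, $k$ is a limit of finite extensions of shifts of $\mathbb F_p\otimes k=B^\flat$. So $k$ is $\xi$-complete, and 8.1 gives $\lim_{\mathcal T}\mathbf T_k(B;X)\simeq k$.

A perfect $\mathbb F_p$-algebra is its own Hochschild homology over $\mathbb F_p$. By iteration, $\mathbf T(k;X)\to k$ is a $p$-adic equivalence for each torus $X$. The same then holds for its base change $\mathbf T(B;X)\to\mathbf T_k(B;X)$. ∎

# Chapter V. Stable stems and a single torus

### Introduction

The compactness argument of section 7 gives no value for $r$. For tori we can replace it by an explicit argument with Euler classes. This yields maps from the finite stages of the tower to the stages of the Adams tower.

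### Summary

Section 10 constructs these maps. Section 11 applies them to the stable stems.

## 10. Comparison with the Adams tower

**10.1. Lemma.** *Let $m\geq1$ and $p^m>N$. There is a nonzero complex representation $W$ of $T^m$ such that:*

*(a) the Euler class of $W$ is nonzero in $H^*(BT^m;\mathbb F_p)$;*

*(b) for $1\le i\le N$ there is a $T^m$-equivariant, $\Sigma_i$-invariant map from $(T^m)^i$ to the unit sphere $S(W)$.*

*Proof.* Let $C\cong(\mathbb Z/p)^m$ be the kernel of multiplication by $p$ on $T^m$. Call a character *good* if it is nontrivial on $C$.

Let $z=(z_1,\dots,z_i)$ with $1\le i\le N$, and suppose that $\sum_l\chi(z_l)=0$ for all good $\chi$. Then the measure $\sum_l\delta_{z_l}$ has the same Fourier coefficients as its average over $C$. So it is $C$-invariant, and $p^m$ divides $i$. This is impossible.

By compactness there is a finite nonempty set of good characters such that $z\mapsto(\sum_l\chi(z_l))_\chi$ vanishes nowhere, for each $1\le i\le N$. Let $W$ be their sum. Normalizing this map gives (b). The Euler class of $W$ is a product of nonzero linear forms over $\mathbb F_p$, which gives (a). ∎

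**10.2. Proposition.** *Suppose $\pi_0k\to\pi_0B$ is onto and $B$ admits the structure of an $\mathbb F_p$-algebra. Let $s,t\ge0$ and $m\geq 1$, with $p^m>s+t$ and $n\ge(s+1)m$. Then the natural map*
$$\pi_tk\longrightarrow\pi_t\operatorname{Tot}_sB^{\otimes_k\bullet+1}$$
*factors through the unit $\pi_tk\to\pi_t\mathbf T_k(B;T^n)^{hT^n}$.*

*Proof.* Using the maps of the tower, we may assume $n=(s+1)m$. Put $N=s+t$ and
$$Q=\operatorname{Tot}_s\big(\tau_{\le N}B^{\otimes_k\bullet+1}\big).$$
The map $\operatorname{Tot}_sB^{\otimes_k\bullet+1}\to Q$ has $(t+1)$-connective fibre, so it is an isomorphism on $\pi_t$. Also, $Q$ has a filtration with $s+1$ quotients, each a retract of an $\mathbb F_p$-module.

By 5.1, $\tau_{\le N}F_N([\bullet])\simeq\tau_{\le N}B^{\otimes_k\bullet+1}$. So $k\to Q$ factors through a map $g:F_N(\emptyset)\to Q$.

Let $Y=\Sigma^{-1}\overline F_N(T^n)$. There is a cofibre sequence
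$$Y^{hT^n}\longrightarrow F_N(\emptyset)^{BT^n}\longrightarrow F_N(T^n)^{hT^n}.$$
We will show that the composite
$$\gamma:\ Y^{hT^n}\longrightarrow F_N(\emptyset)^{BT^n}\longrightarrow F_N(\emptyset)\xrightarrow{\ g\ }Q$$
is null, where the middle map is evaluation at the base point. Then $F_N(\emptyset)^{BT^n}\to Q$ extends over $F_N(T^n)^{hT^n}$. This spectrum receives a map from $\mathbf T_k(B;T^n)^{hT^n}$ under $k$, so the proposition follows.

Take $W$ as in 10.1. Write $T^n=(T^m)^{s+1}$, and let $W_0,\dots,W_s$ be the pullbacks of $W$ along the projections. Consider the cofibre sequences of spectra with $T^n$-action
$$S(W_b)_+\longrightarrow\mathbb S\xrightarrow{\ a_b\ }S^{W_b}.$$
If $D$ is elementary of degree at most $N$, then 10.1(b) gives an equivariant section of $S(W_b)_+\otimes D(T^n)\to D(T^n)$. So $a_b\otimes D(T^n)$ is null. By 5.3 and 1.2, there is an $r\geq1$ such that $a_b^{\otimes r}\otimes Y$ is null for all $b$.

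Let $V=W^{\oplus r}$, with pullbacks $V_b$. We have shown that each map $S(V_b)_+\otimes Y\to Y$ has an equivariant section. Combining these sections gives one of $P_+\otimes Y\to Y$, where $P=S(V)^{s+1}$. Hence the equivariant map $Y\to F_N(\emptyset)\to Q$ lifts to $P_+\otimes Q$.

The action of $T^m$ on $S(V)$ has no homological fixed point modulo $p$. Indeed, in the Gysin sequence
$$\pi_0(\mathbb F_p\otimes S(V)_+)^{hT^m}\longrightarrow H^0(BT^m;\mathbb F_p)\longrightarrow H^{*}(BT^m;\mathbb F_p)$$
the second map is multiplication by $e(W)^r\ne0$. By 6.2 there is a witness $K$ over $\mathbb F_p$. Let $Z=\Gamma(K;S(V)_+)$, with its map $\theta:Z\to\mathbb S$.

The map $\gamma$ now factors as
$$Y^{hT^n}\longrightarrow(P_+\otimes Q)^{hT^n}\longrightarrow\Gamma(K^{s+1};P_+\otimes Q)\simeq Z^{\otimes s+1}\otimes Q\xrightarrow{\ \theta^{\otimes s+1}\otimes Q\ }Q .$$
The map $\theta$ becomes null after tensoring with any retract of an $\mathbb F_p$-module. So the last arrow is null by 1.2. ∎

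## 11. Detection of the stable stems

Let $A_s=\operatorname{Tot}_s\mathbb F_p^{\otimes\bullet+1}$, the $s$-th stage of the Adams tower. An element of $\pi_t\mathbb S$ has mod $p$ Adams filtration at most $s$ exactly when it is nonzero in $\pi_tA_s$.

**11.1. Theorem.** *Let $B$ be a connective ring such that $p$ is not invertible in $\pi_0B$, for example $\mathbb F_p$.*

*(a) Let $x\in\pi_t\mathbb S$ have Adams filtration at most $s$. If $m\geq1$, $p^m>s+t$ and $n\ge(s+1)m$, then $x$ has nonzero image in $\pi_t\mathbf T(B;T^n)^{hT^n}$.*

*(b) For each $t>0$ there is an $n_0$, independent of $B$, such that for $n\ge n_0$ the unit embeds the $p$-primary part of $\pi_t\mathbb S$ as a direct summand of $\pi_t\mathbf T(B;T^n)^{hT^n}$.*

*Proof.* Choose a ring map from $B$ to a perfect field $\kappa$ of characteristic $p$, and let $k=\mathbb S_{W(\kappa)}$. As $\kappa=k\otimes\mathbb F_p$, we have
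$$\operatorname{Tot}_s\kappa^{\otimes_k\bullet+1}\simeq k\otimes A_s .$$
Lift an $\mathbb F_p$-basis of $\kappa$ containing $1$ to $\pi_0k$. This exhibits $k$ as the $p$-completion of a sum of spheres, one of which is the unit. Since $A_s$ is killed by a power of $p$, the map $A_s\to k\otimes A_s$ has a retraction.

Apply 10.2 to $k\to\kappa$, and precompose with $\mathbf T(B;T^n)^{hT^n}\to\mathbf T_k(\kappa;T^n)^{hT^n}$. For $n$ as in (a), we obtain a factorization of the natural map
$$\pi_t\mathbb S\longrightarrow\pi_t\mathbf T(B;T^n)^{hT^n}\longrightarrow\pi_tA_s.\tag{11a}$$
This proves (a).

For (b), let $\pi$ be the $p$-primary part of $\pi_t\mathbb S$, a finite group. The groups $\pi_tA_s$ are finite, and $\lim_sA_s=\mathbb S^\wedge_p$ by 3.1(b). So $\pi=\lim_s\pi_tA_s$.

Choose $s_0$ such that $\pi\to\pi_tA_{s_0}$ is injective. By finiteness, there is an $s\ge s_0$ such that the image of $\pi_tA_s\to\pi_tA_{s_0}$ equals the image of $\pi$. Thus $\pi\to\pi_tA_s$ has a retraction. Now use (11a) for this $s$. ∎

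**11.2. Example.** At $p=2$, Mahowald's element $\eta_j\in\pi_{2^j}\mathbb S$, for $j\ge3$, has Adams filtration $2$. It is therefore nonzero in $\mathbf T(\mathbb F_2;T^n)^{hT^n}$ for all $n\ge3j+3$.
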